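\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The $L^2$-Betti numbers of closed manifolds\\ with metanilpotent fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the set of $L^2$-Betti numbers of universal coverings of closed manifolds with virtually metanilpotent fundamental group. It consists of the non-negative reals which an algorithm can approximate within $\varepsilon$ while revising its answer only polynomially many times in $1/\varepsilon$. These numbers form the non-negative part of a real closed field.

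A single finitely presented solvable group of derived length three already gives all non-negative computable numbers, as well as Chaitin's halting probability. General finitely presented solvable groups give strictly more numbers than metanilpotent ones.
\end{abstract}

\noindent 2020 Mathematics Subject Classification 20F16 (primary), 03D78, 20F10, 55N25 (secondary).

\section{Introduction}

Atiyah \cite{At} asked whether the $L^2$-Betti numbers of a normal covering of a closed manifold can be irrational. Austin \cite{Au} proved that they can. Pichot, Schick and \.Zuk \cite{PSZ} and, independently, Grabowski \cite{Gr} then showed that every non-negative real number occurs for some normal covering, and that every non-negative computable number occurs for a universal covering.

The result for universal coverings leaves two things to be desired.
\begin{itemize}
\item The fundamental groups come from Higman's embedding theorem. They contain free subgroups, although the groups in which the calculation of \cite{PSZ} takes place are solvable. Particular irrational values arise from finitely presented metabelian groups \cite{Gr,Gr2}, but these groups give only computable numbers.
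\item Some non-computable values occur, and both papers ask for a description of all values. Exact descriptions are known when the Turing degree of the word problem is bounded and finite presentability is dropped, or when the word problem is solvable, in both cases under a determinant hypothesis \cite{Groth,LU}. For finitely presented sofic groups, Grabowski \cite{Gr} observed that the values are computable from the halting problem, and that this bound is far from what the constructions achieve.
\end{itemize}

In this paper we settle both points for virtually metanilpotent groups, that is, groups with a nilpotent-by-nilpotent subgroup of finite index. Say that a real number $x$ is \emph{$f$-approximable} if some algorithm, on input $n$, prints a non-empty list of at most $f(n)$ rational numbers, the last of which is within $2^{-n}$ of $x$. The algorithm need not halt, so one cannot tell when the list is complete. Let $\cP$ be the set of numbers which are $2^{O(n)}$-approximable. Our main result, Theorem \ref{thm:main}, says:
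\begin{quote}
\emph{The $L^2$-Betti numbers of universal coverings of closed manifolds with virtually metanilpotent fundamental group are exactly the non-negative elements of $\cP$. Each of them occurs for a closed $7$-manifold whose fundamental group is solvable of derived length at most three.}
\end{quote}
The set $\cP$ is a real closed field. It contains every limit of a bounded increasing computable sequence of rationals, for instance Chaitin's halting probability.

It is natural to expect the same answer for all solvable fundamental groups. We disprove this in Theorem \ref{thm:solv}: one finitely presented solvable group gives all non-negative $2^{o(n^2)}$-approximable numbers. We do not determine the exact set for solvable or amenable groups. There we have only this lower bound and a much larger upper bound.

As usual, the work is algebraic. We construct finitely presented groups $G$ and matrices $A$ over $\Q[G]$ with
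\[
\dim_G\ker A=\beta_1+\beta_2\sum_{n\ge1}j_n\theta^n ,
\]
where $\beta_1,\beta_2,\theta$ are fixed rational numbers. Formulas of this shape also appear in \cite{PSZ}. The new feature is that the digit $j_n$ may be revised $b^n$ times while the relations of $G$ are enumerated, where $b$ is arbitrarily large and $\theta$ does not depend on $b$. The operator finds the last revision by an adaptive search through central elements of $G$. For the converse we combine F\o lner sets with a bound on chains of subgroups in nilpotent groups.

Several ingredients are borrowed. Running a machine on the Pontryagin dual of an abelian subgroup is Grabowski's idea \cite{Gr}, and prescribing that subgroup by linear relations comes from \cite{Au,PSZ}. Computing with registers of unknown content goes back to Ben-Or and Cleve \cite{BC}; see also \cite{Cat}. The first finitely presented solvable groups with unsolvable word problem are due to Kharlampovich \cite{Kh}. Our groups are closer to the triangular matrix groups used for the same purpose by Baumslag, Gildenhuys and Strebel \cite{BGS}. They are variants of Abels' groups \cite{Ab}, for which see \cite{SR} in positive characteristic. We prove the versions that we need.

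\section{Preliminary remarks}

For a group $G$, let $\cC(G)$ be the set of numbers $\dim_G\ker A$, where $A$ is a finite matrix over $\Q[G]$. This set is closed under addition. It contains the $L^2$-Betti numbers of all normal coverings of closed manifolds with deck group $G$. If $G$ is finitely presented, each element of $\cC(G)$ is the third $L^2$-Betti number of the universal covering of a closed $7$-manifold with fundamental group $G$; see \cite[Lemma 10.5]{Lu} and \cite{GLSZ}.

For an integer $\kappa\ge1$, let $\cP_\kappa$ be the set of numbers which are $C2^{\kappa n}$-approximable for some $C$. Thus $\cP=\bigcup_\kappa\cP_\kappa$. Let $\cQ$ be the set of numbers which are $f$-approximable for some $f$ with $\log f(n)=o(n^2)$. All these sets are preserved by affine maps with rational coefficients.

A number is \emph{weakly computable} if it is the limit of a computable sequence of rationals of finite total variation \cite{AWZ}. Such a number lies in $\cP_1$: print the first term, and then each term which differs from the last printed one by more than $2^{-n}$.

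Counting revisions is a standard way to classify real numbers, compare \cite{ZLB}, and the next lemma is of a familiar kind.

\begin{lemma}\label{lem:classes}
The set $\cP$ is a real closed field, and $\cP_\kappa\subsetneq\cP\subsetneq\cQ$ for all $\kappa$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_k\in\cP$, and let $F$ be computable and Lipschitz near $(x_1,\dots,x_k)$. Recomputing $F$ whenever one of its arguments is revised shows that $F(x_1,\dots,x_k)\in\cP$. This applies to the field operations, and to a simple real root of a polynomial as a function of its coefficients. The first claim follows.

Let $g$ be computable and increasing, and let $e(n)$ be a computable sequence in which every algorithm occurs infinitely often. We define $x=\sum_{n\ge1}d_n4^{-n}$ with $d_n\in\{0,1\}$. Modulo $1$, the number $4^{n-1}x$ will lie in $I_{d_n}$, where $I_0=[0,\frac1{12}]$ and $I_1=[\frac14,\frac13]$. Start with $d_n=0$ and run $e(n)$ on input $2n+2$. After each of its first $g(n)$ outputs $q$, reset $d_n$ so that $4^{n-1}q$ has distance more than $\frac1{16}$ from $I_{d_n}$ in $\R/\Z$. The last such $q$ satisfies $|q-x|>2^{-2n-2}$.

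Hence $x$ is $(1+ng(n))$-approximable, but it is not $f$-approximable if $f(2n+2)\le g(n)$ for large $n$. Take $g(n)=2^{(2\kappa+1)n}$ and $g(n)=n^n$.
\end{proof}

\section{The operator of an automaton}

Let $V$ be a normal elementary abelian $2$-subgroup of a countable group $G$. Then $G$ acts on $\Omega=\Hom(V,\F)$ by $(g\omega)(v)=\omega(g^{-1}vg)$ and preserves the Haar probability measure $\mu$. By Fourier transform, a clopen set $U\subset\Omega$ gives a projection $e_U\in\Q[V]$ of trace $\mu(U)$, and $ge_Ug^{-1}=e_{gU}$.

An \emph{automaton} has a finite set of states, two distinct states $q_{\rm in},q_{\rm acc}$, and finitely many instructions $(q,U,g,q')$. Here $q\neq q_{\rm acc}$, $g\in G$, and the clopen sets $U$ belonging to the same $q$ are disjoint. Such an instruction sends $(q,\omega)$ to $(q',g\omega)$ if $\omega\in U$. The point $\omega$ is \emph{accepted} if the run from $(q_{\rm in},\omega)$ reaches $q_{\rm acc}$. We use the following simple form of the method of \cite{Gr}.

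\begin{lemma}\label{lem:aut}
Suppose that $g_k\cdots g_1=1$ whenever $g_1,\dots,g_k$ are the group elements applied in an accepting run. If $p$ is the measure of the set of accepted points, then $1-p\in\cC(G)$.
\end{lemma}

\begin{proof}
Let $P$ be the matrix, indexed by states, whose $(q,q')$-entry is the sum of $e_Ug^{-1}$ over the instructions $(q,U,g,q')$. By hypothesis the $(q_{\rm in},q_{\rm acc})$-entry of $P^k$ is $e_{U_k}$, where $U_k$ is the set of points accepted after exactly $k$ steps. Choose a rational $\lambda>0$ with $\lambda\|P\|<1$, and consider the equations
\[
((1-\lambda P)y)_q=0\quad(q\ne q_{\rm acc}),\qquad y_{q_{\rm in}}=0 .
\]
The operator $1-\lambda P$ is invertible. Therefore $y\mapsto((1-\lambda P)y)_{q_{\rm acc}}$ identifies the solutions with the kernel of $\sum_k\lambda^ke_{U_k}$ on $\ell^2(G)$. The $U_k$ are disjoint, so this kernel has dimension $1-p$.
\end{proof}

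\section{Tapes and tables}\label{sec:tables}

The next definition is modelled on Hall's centre-by-metabelian group \cite{Ha}. Our convention is $[x,y]=xyx^{-1}y^{-1}$.

\begin{definition}
A \emph{Hall system} on $\Z^d$ in $G$ consists of a subgroup $V$ as above, a homomorphism $\Z^d\to G$, $v\mapsto t^v$, and elements $\alpha\in G$, $c\in V$. With $c_v=t^vct^{-v}$ and $z(v)=[\alpha,c_v]\in V$, we require:
\begin{enumerate}
\item $\alpha^2=1$, and the conjugates $t^v\alpha t^{-v}$ commute;
\item each $z(v)$ commutes with $\alpha$ and all $t^u$;
\item the $c_v$ are linearly independent modulo the span of the $z(v)$.
\end{enumerate}
A \emph{doubling} is an element $\Phi\in G$ with $\Phi t^v\Phi^{-1}=t^{2v}$ for all $v$.
\end{definition}

For $\omega\in\Omega$ put $\chi(v)=\omega(c_v)$ and $\zeta(v)=\omega(z(v))$. The $\chi(v)$ are independent fair bits, independent also of $\zeta$. Applying $t^{-u}$ replaces $\chi$ by $\chi(\,\cdot+u)$; we call this \emph{shifting by $u$}. Applying $\alpha$ replaces $\chi$ by $\chi+\zeta$. Neither operation changes $\zeta$.

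A \emph{tape} is a Hall system on $\Z$ in which $z(v)$ is non-trivial exactly for $v=0$. On the event $\zeta(0)=1$, an automaton can use $\chi$ as the tape of a Turing machine: it can read $\chi(0)$, flip this bit with $\alpha$, and move the head.

A second kind of Hall system will store a recursively enumerable set. We treat two cases together:
\[
\text{(P)}\quad b_n=b\ \text{ for a fixed } b\ge2,\qquad\qquad \text{(Q)}\quad b_n=2^n .
\]
A \emph{name} is a tuple $(e,n,i;\eta_1,\dots,\eta_m)$ with integers $e,i\ge0$, $n\ge1$, $0\le m\le n$, and $\eta_j\in\F^{b_n}$. Coordinates in $\F^{b_n}$ are indexed by $0\le l<b_n$. Let $W_0,W_1,\dots$ be a standard enumeration of the recursively enumerable sets of tuples $(n,i;\eta_1,\dots,\eta_m)$. The set $W$ of names $(e,\tau)$ with $\tau\in W_e$ is recursively enumerable.

We encode names in a lattice $\Z^d=\Z^3\oplus\Lambda$. Put $v_{e,n,i}=(2^e-1,2^n-1,2^i-1)\in\Z^3$. In case (P), $\Lambda$ has a basis $\epsilon_{l,a}$ with $0\le l<b$ and $a\in\F$. In case (Q) it has a basis $\epsilon_0,\epsilon_1$. For $\sigma\in\F^{b_n}$ put
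\[
\text{(P)}\quad u_j(\sigma)=\sum_l2^j\epsilon_{l,\sigma(l)},\qquad\qquad
\text{(Q)}\quad u_j(\sigma)=\sum_l2^{jb_n+l}\epsilon_{\sigma(l)} .
\]
The \emph{addresses} of the name $(e,n,i;\eta_1,\dots,\eta_m)$ are the vectors
\[
v_{e,n,i}+\sum_{j=0}^mu_j(\sigma+\eta_j),\qquad \sigma\in\F^{b_n},\quad\eta_0=0 .
\]
An algorithm can recover the name from an address by reading binary digits, lowest first. It knows when it has seen all non-zero digits, because each stored bit puts a $1$ in one of two coordinates.

\begin{definition}
A \emph{table} is a Hall system on $\Z^d$ with the following properties. For an address $v$, the element $z(v)$ depends only on the name. It is trivial for names in $W$, and the elements belonging to the remaining names are linearly independent. In case (Q) we also require a doubling.
\end{definition}

In a table we can thus evaluate $\zeta$ on names. It vanishes on $W$, and its other values are independent fair bits. Finitely presented groups with tapes and tables are constructed in Section \ref{sec:fp}.

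\section{Calculation of the von Neumann dimension}

Let $G_0$ contain a table and let $G_1$ contain a tape.

\begin{proposition}\label{prop:calc}
There is an absolute constant $h\ge1$ with the following property. Put
\[
\theta=2^{-h-1},\quad D=4/\theta,\quad\beta_2=2^{-2h-4},\quad\beta_1=D\Bigl(1-\frac{\beta_2}{2^h-1}\Bigr).
\]
Suppose that an algorithm prints, on input $n\ge1$, a non-empty list of at most $b_n^{\,n}$ elements of $\{0,\dots,D\}$, ending with $j_n$. Then
\[
\beta_1+\beta_2\sum_{n\ge1}j_n\theta^n\in\cC(G_0\times G_1^3).
\]
\end{proposition}

\begin{proof}
Fix $e$; it will be chosen in Step 3. For each $n$, the function $\zeta$ of the table determines vectors $\eta_1,\dots,\eta_n\in\F^{b_n}$ and bits $o_{n,i}$ by
\[
\eta_m(l)=\zeta(e,n,l;\eta_1,\dots,\eta_{m-1}),\qquad o_{n,i}=\zeta(e,n,i;\eta_1,\dots,\eta_n).
\]

\emph{Step 1: the automata.} We define one automaton for each $0\le i<D$. It first checks that $\zeta(0)=1$ on all three tapes. It divides the first tape into cells of $h$ bits, and checks that, starting at cell $0$, they read $\#\,\square^n\,\#$ for some $n\geq1$. Here $\#$ and $\square$ are two fixed symbols. These events are disjoint for different $n$, have probability $2^{-3-h(n+2)}$, and are independent of the table. Outside them the automaton does not accept.

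The marked cells are the work space. The first $b_n$ bits of the other two tapes are registers $\sigma$ and $\rho$, whose initial contents are arbitrary. We need procedures with the following net effects:
\[
M_m^\pm:\ \text{shift the table by }\pm\sum_{j=0}^mu_j(\sigma+\eta_j);\qquad
R_m:\ \text{add $\eta_m$ to $\rho$};\qquad
A_m:\ \text{add $\eta_m$ to $\sigma$}.
\]
The procedure $M_0^\pm$ shifts by $\pm u_0(\sigma)$. For $1\le m\le n$ define:
\begin{itemize}
\item[$R_m$:] do twice: $M_{m-1}^+$; add $\chi(v_{e,n,l})$ to $\rho(l)$ for each $l$; $M_{m-1}^-$; apply $\alpha$.
\item[$A_m$:] do twice: add $\rho$ to $\sigma$; $R_m$.
\item[$M_m^\pm$:] $M_{m-1}^\pm$; $A_m$; shift by $\pm u_m(\sigma)$; $A_m$.
\end{itemize}
By induction they have the stated effects for all values of $\chi,\sigma,\rho$. Indeed, in $R_m$ the shifts cancel, since they do not depend on $\rho$. The two rounds add $\chi(v)$ and $\chi(v)+\zeta(v)$ to $\rho(l)$, where $v$ is an address of $(e,n,l;\eta_1,\dots,\eta_{m-1})$. The two rounds of $A_m$ add $\rho$ and $\rho+\eta_m$ to $\sigma$ and restore $\rho$. The claim for $M_m^\pm$ follows. The same induction shows that the product of the elements of $G_0$ applied is $1$ for $R_m$ and $A_m$, and is the stated shift for $M_m^\pm$.

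The automaton computes $o_{n,i}$ in the manner of $R_m$. It uses $M_n^\pm$, reads $\chi(v_{e,n,i})$, and keeps the sum of the two readings in its state. It then restores the work space, returns all heads, and accepts if $o_{n,i}=1$. Every bit of every tape has now been flipped an even number of times. Hence the product of all group elements applied is $1$, and Lemma \ref{lem:aut} applies.

\emph{Step 2: the work space suffices.} The recursion needs a counter for $m$ and a stack of $O(n)$ return addresses of bounded size. No $\eta_j$ is ever stored in the work space. The non-recursive steps can share a bounded number of counters of $O(n)$ bits. In case (P) these count the unit steps in shifts of length at most $2^n$. In case (Q) they run through $l<2^n$ and implement $t^{2^kv}=\Phi^kt^v\Phi^{-k}$ for $k\le(n+1)2^n$.

Everything bounded in terms of $e$ and $i$, or of $b$ in case (P), is kept in the finite set of states. The constants in $O(n)$ are therefore absolute, and we choose $h$ so that the computation fits into the marked cells. In particular $h$ does not depend on $b$.

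\emph{Step 3: the choice of $e$.} Let $\dir(\eta)$ be the least $l$ with $\eta(l)=1$, and put $\dir(0)=\infty$. Let $g_0,\dots,g_N$ be the list printed on input $n$, so that $N<b_n^{\,n}$ and $g_N=j_n$. When $g_k$ appears, write $k$ in base $b_n$ with digits $k_1,\dots,k_n$, most significant first, and enumerate all tuples
\begin{align*}
&(n,l;\eta_1,\dots,\eta_m)&&\text{with } m<n,\ \dir(\eta_j)=k_j\text{ for } j\le m,\ l<k_{m+1},\\
&(n,i;\eta_1,\dots,\eta_n)&&\text{with }\dir(\eta_j)=k_j\text{ for } j\le n,\ i<g_k .
\end{align*}
Doing this for all $n$ gives a recursively enumerable set. Let it be $W_e$.

\emph{Step 4: the probabilities.} Each of $\eta_1,\dots,\eta_n$ and $o_{n,i}$ is read from names that have not been read before. Suppose that $\dir(\eta_j)=N_j$ for $j\le m$, where $m<n$. Every $k\le N$ with the same first $m$ digits has $k_{m+1}\le N_{m+1}$. So $\eta_{m+1}(l)$ vanishes for $l<N_{m+1}$ and is a fair bit otherwise. Thus $\dir(\eta_{m+1})$ equals $N_{m+1}$ with probability $\frac12$, and is larger in the other case.

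With probability $2^{-n}$ the directions therefore spell $N$. Then exactly $j_n$ of the bits $o_{n,i}$ are forced to vanish, and the others are fair. Otherwise the sequence of directions is lexicographically larger than $N$, and all $o_{n,i}$ are fair. Hence
\[
\sum_{i<D}\mu(o_{n,i}=1)=\tfrac12(D-2^{-n}j_n).
\]
Adding the $D$ dimensions given by Lemma \ref{lem:aut}, we obtain
\[
D-\sum_{n\ge1}2^{-4-h(n+2)}(D-2^{-n}j_n)=\beta_1+\beta_2\sum_{n\ge1}j_n\theta^n .\qedhere
\]
\end{proof}

\section{Approximable numbers as dimensions of kernels}

\begin{proposition}\label{prop:real}
Let $G=G_0\times G_1^4$. In case \textup{(P)} with $b=2^{\kappa(h+1)+1}$, the set $\cC(G)$ contains all non-negative elements of $\cP_\kappa$. In case \textup{(Q)} it contains all non-negative elements of $\cQ$.
\end{proposition}

\begin{proof}
Let $y\in[1,2]$ belong to the class in question, with bound $f$. Let $q_n$ be the last guess for $y$ at precision $\theta^n$. Put $s_0=0$ and $s_n=\theta^n(\lfloor\theta^{-n}q_n\rfloor-2)$ for $n\ge1$. Then
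\[
y-4\theta^n<s_n\le y-\theta^n\qquad(n\ge0).
\]
Since $\theta\le\frac14$, the integers $j_n=\theta^{-n}(s_n-s_{n-1})$ lie in $\{0,\dots,D\}$, and $y=\sum j_n\theta^n$.

Print a new guess for $j_n$, truncated to this range, whenever the guess for $q_n$ or $q_{n-1}$ changes. The list has length at most $f((h+1)n)+f((h+1)(n-1))$, which is at most $b_n^{\,n}$ for large $n$. For the remaining finitely many $n$, build the correct digit into the algorithm. Proposition \ref{prop:calc} gives $\beta_1+\beta_2y\in\cC(G_0\times G_1^3)$.

The rational group ring of the fourth copy of $G_1$ contains projections of trace $2^{-k}$ for all $k$. Requiring solutions to lie in the image of such a projection multiplies the dimension by $2^{-k}$. Taking block sums, we get $\lambda(\beta_1+\beta_2y)\in\cC(G)$ for every positive dyadic rational $\lambda$. Given $x>0$ in the class, choose $\lambda$ so that $y=(x/\lambda-\beta_1)/\beta_2$ lies in $[1,2]$. The case $x=0$ is trivial.
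\end{proof}

\section{Structure of some triangular groups}

For a finite set $Y$ of variables, put $R_Y=\F[y^{\pm1},(1+y)^{-1}\mid y\in Y]$. Let $T_Y$ be the group of units generated by the $y$ and $1+y$. It spans $R_Y$. The next lemma is essentially due to Baumslag.

\begin{lemma}\label{lem:BS}
If $M$ is a finitely generated $R_Y$-module, then $M\rtimes T_Y$ is finitely presented.
\end{lemma}

\begin{proof}
By the theorem of Bieri and Strebel \cite{BS}, it suffices that for each non-zero homomorphism $\nu\colon T_Y\to\R$ the module $M$ is finitely generated over one of the monoids $\{\nu\ge0\}$, $\{\nu\le0\}$. For some $y$ the values of $\nu$ on $1,y,1+y$ are not all equal. After changing the sign of $\nu$, their minimum is attained only once. These three units sum to zero, so $1=u+u'$ with $u,u'\in T_Y$ and $\nu(u),\nu(u')>0$. Writing $g=g(u+u')^k$ with $k$ large shows that $\{\nu\ge0\}$ spans $R_Y$.
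\end{proof}

Let $B$ be an $R_Y$-bimodule which is finitely generated on each side. Let $2\le p\le n-2$, and choose sets of variables
\[
\emptyset=Y_1\subset\dots\subset Y_p=Y=Y_{p+1}\supset\dots\supset Y_n=\emptyset .
\]
Write $R_i,T_i$ for $R_{Y_i},T_{Y_i}$. Let $\Gamma$ be the group of upper triangular $n\times n$ matrices with $i$-th diagonal entry in $T_i$, and with $(i,j)$-entry, for $i<j$, in
\[
R_j\ \text{ if } j\le p,\qquad B\ \text{ if } i\le p<j,\qquad R_i\ \text{ if } p<i .
\]
We denote the diagonal subgroup by $T$, the elementary matrices by $x_{ij}(a)$, and the group they form for fixed $i,j$ by $X_{ij}$.

\begin{proposition}\label{prop:abels}
The group $\Gamma$ is finitely presented.
\end{proposition}

\begin{proof}
We use the following observation. Let $X,X'$ be two of the groups $X_{ij}$. Suppose that $X$ is finitely generated over $T$, that some $T_k$ centralizes $X$, and that $X'$ is finitely generated over $T_k$. Then, given the relations of $X\rtimes T$ and $X'\rtimes T$, finitely many further relations imply $[X,X']=1$. Indeed, impose commutation of module generators, conjugate by $T_k$, and then conjugate by $T$.

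The same argument applies to relations $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$, once $X_{il}$ commutes with $X_{ij}$ and $X_{jl}$, since the valid instances are then closed under addition in each variable.

\emph{The case $n=4$.} For $(i,j)\ne(1,4)$ the group $X_{ij}\rtimes T$ is finitely presented by Lemma \ref{lem:BS}. Amalgamate these five groups along $T$. The groups $X_{12},X_{24}$ are finitely generated over $T_2$ and centralized by $T_3$. For $X_{13},X_{34}$ the roles are reversed, and $X_{23}$ is finitely generated over each of $T_2,T_3$. By the observation, finitely many relations impose the commutator relations of $\Gamma$ for all pairs except $(X_{12},X_{24})$ and $(X_{13},X_{34})$. Call the resulting group $\widehat\Gamma$.

In $\widehat\Gamma$, conjugate $x_{24}(bc)=[x_{23}(b),x_{34}(c)]$ by $x_{12}(a)$. The result is
\[
[x_{13}(ab)x_{23}(b),x_{34}(c)]=x_{24}(bc)\,[x_{13}(ab),x_{34}(c)],
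\]
and the two factors on the right commute. Thus $[x_{12}(a),x_{24}(bc)]=[x_{13}(ab),x_{34}(c)]$. Define $x_{14}(b)=[x_{12}(1),x_{24}(b)]$. Taking $a=1$, and then $c=1$, gives
\[
[x_{13}(b),x_{34}(c)]=x_{14}(bc),\qquad[x_{12}(a),x_{24}(b)]=x_{14}(ab).
\]
By the first formula $x_{14}(b)$ commutes with $X_{12}$, $X_{24}$ and $T_2$. By the second it commutes with $X_{13}$, $X_{34}$ and $T_3$. It also commutes with $X_{23}$, which centralizes $X_{13}$ and changes $x_{34}(c)$ only by an element of $X_{24}$. So $x_{14}$ is central, and hence additive. Every element of $\widehat\Gamma$ is now an ordered product of one element from $T$ and one from each $X_{ij}$. Therefore $\widehat\Gamma=\Gamma$.

\emph{The case $n\ge5$.} We use induction. By symmetry assume $p\ge3$. For $k=1,2$ let $\Gamma_k$ be generated by $T$ and the $X_{ij}$ with $i,j\ne k$. Each $\Gamma_k$ has a normal subgroup of the same type as $\Gamma$ and of size $n-1$, with quotient $T_2$. So it is finitely presented. The intersection $\Gamma_1\cap\Gamma_2$ is generated by $T$ and the $X_{i,i+1}$ with $i\ge3$, and is thus finitely generated.

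Amalgamate $\Gamma_1$ and $\Gamma_2$ along it, and attach $X_{12}\rtimes T$ along $T$. Finitely many further relations give, in turn,
\begin{align*}
&[X_{13},X_{23}]=1&&\text{(Lemma \ref{lem:BS} for $R_3\oplus R_3$)},\\
&[X_{13},X_{24}]=[X_{23},X_{14}]=1&&\text{(the observation, with $T_4$)},\\
&[X_{13},X_{12}]=[X_{i,i+1},X_{12}]=1\quad(i\ge3)&&\text{(with $T_2$)},\\
&[x_{12}(a),x_{23}(b)]=x_{13}(ab)&&\text{(with $T_3$)}.
\end{align*}
We deduce the other commutator relations, using that $X_{il}=[X_{ij},X_{jl}]$ in $\Gamma_1$ and $\Gamma_2$. The group $X_{13}$ commutes with $X_{23}$, $X_{24}$ and all $X_{4j}$, hence with all $X_{2j}$. Likewise $X_{23}$ commutes with $X_{1j}$ for $j\ge3$. For $j,l\ge4$, the group $X_{2l}$ commutes with $X_{13}$ and $X_{3j}$, hence with $X_{1j}$. Next, $X_{12}$ commutes with all $X_{ij}$ with $i\ge3$, and so with all $X_{1j}$. Finally, conjugating $x_{2j}(b)=[x_{23}(1),x_{3j}(b)]$ by $x_{12}(a)$ gives $x_{2j}(b)x_{1j}(ab)$. As before, these relations give a normal form, so we have presented $\Gamma$.
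\end{proof}

\section{Finitely presented groups}\label{sec:fp}

A \emph{stack system} consists of a finite set $\Sigma$, an integer $r\ge1$ and finitely many rules. A rule consists of one or two \emph{patterns} $(q,a,b)$, where $q\in\Sigma$, $a\in\{1,2\}^r$ and $b\in\Z^r$ with $0\le b_i<a_i$. Let $M$ be the $\F$-vector space with generating set $\Sigma\times\Z^r$ and, for each rule and each $v\in\Z^r$, the relation
\[
(q,av+b)=0\qquad\text{or}\qquad(q,av+b)=(q',a'v+b'),
\]
respectively. Products are taken coordinatewise.

\begin{proposition}\label{prop:stack}
Let a stack system and $q_0\in\Sigma$ be given. There is a finitely presented group with a Hall system on $\Z^r$ in which the $z(v)$ satisfy exactly the linear relations of the elements $(q_0,v)\in M$. It can be chosen in either of two ways:
\begin{enumerate}
\item nilpotent-by-abelian, of derived length at most three;
\item nilpotent-by-metabelian, with a doubling.
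\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $R=R_w$, where $w=\{w_1,\dots,w_r\}$. For each occurrence $\pi=(q,a,b)$ of a pattern in a rule, let $\varphi_\pi$ be the endomorphism $w_i\mapsto w_i^{a_i}$ of $R$. It is defined because $1+w_i^2=(1+w_i)^2$. Let $e_\pi R$ be the free right module of rank one, with left action $fe_\pi=e_\pi\varphi_\pi(f)$. It is finitely generated on the left, since $\varphi_\pi(T_w)$ has finite index in $T_w$. With the ordinary bimodule structure on each $e_qR$, put
\[
B=\bigoplus_{q\in\Sigma}e_qR\ \oplus\ \bigoplus_\pi e_\pi R .
\]
Let $I$ be the right submodule generated by the elements $e_\pi+e_qw^b$. Let $J$ be the left submodule with one generator $e_\pi$ or $e_\pi+e_{\pi'}$ for each rule. Put $\psi_\pi(f)=w^b\varphi_\pi(f)$. Then $B/(I+J)$ is the quotient of $\bigoplus_qe_qR$ by the span of the elements
\[
e_q\psi_\pi(f)\qquad\text{or}\qquad e_q\psi_\pi(f)+e_{q'}\psi_{\pi'}(f),\qquad f\in R .
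\]

In one variable, partial fractions give
\[
R=\F[w^{\pm1}]\oplus\{f/(1+w)^k\mid k\geq1,\ f\in\F[w],\ \deg f<k\}.
\]
Both summands are preserved by $\psi_\pi$, since $0\le b<a$. Taking tensor products, we see that in any number of variables the Laurent polynomials have a complement preserved by all $\psi_\pi$. Hence $(q,v)\mapsto e_qw^v$ embeds $M$ into $B/(I+J)$.

Form $\Gamma$ with $n=4$. Divide out the subgroup $x_{13}(I)\,x_{24}(J)\,x_{14}(I+J)$, which is the normal closure of finitely many elements. The quotient is finitely presented by Proposition \ref{prop:abels}. Its unitriangular subgroup is nilpotent and metabelian, with abelian quotient. Let $V$ be the image of $X_{14}X_{24}X_{34}$, and put
\[
\alpha=x_{13}(e_{q_0}),\qquad c=x_{34}(1),\qquad t^v=w^v\in T_3 .
\]
This is a Hall system, with $c_v=x_{34}(w^v)$ and $z(v)=x_{14}(e_{q_0}w^v)$.

(2) Take new variables $y=\{y_1,\dots,y_r\}$ and $s$. Form $\Gamma$ with $n=7$, $p=3$, the bimodule $B\otimes_{\F}R_{y\cup\{s\}}$, and the sets of variables
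\[
\emptyset,\quad w,\quad w\cup y\cup\{s\},\quad w\cup y\cup\{s\},\quad w\cup y,\quad w,\quad\emptyset .
\]
Substitute $y_i^2$ for $y_i$ in all entries, and multiply the entries in the bimodule by $s$. This is an injective endomorphism of $\Gamma$. Its ascending HNN extension is finitely presented and equals $\Gamma_\infty\rtimes\langle\Phi\rangle$. Here $\Gamma_\infty$ is the matrix group obtained by adjoining all $2$-power roots of $y_i$ and $1+y_i$ wherever these variables occur. The extension is nilpotent-by-metabelian.

Let $K$ be the right module generated by the $e_{q_0}(y_i+w_i)$ over the enlarged ring $R_5$. Write $I^*,J^*,K^*$ for the sums of all translates of $I,J,K$ under $\langle\Phi\rangle$. Divide out
\[
x_{15}(K^*)\ x_{16}(I^*+K^*)\ x_{27}(J^*)\ x_{17}(I^*+J^*+K^*).
\]
This is the normal closure of the finitely many generators of $K$, $I$ and $J$, placed in the positions $(1,5)$, $(1,6)$ and $(2,7)$.

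We claim that $B\cap(I^*+J^*+K^*)=I+J$. On each coordinate of the enlarged bimodule, take the constant term of the Laurent polynomial part with respect to $s$. Substitute $y_i=w_i$, which gives an element of the perfect closure of $R$, and apply an $\F$-linear retraction onto $R$. The resulting map is the identity on $B$ and kills $K$. It also kills the translates of $I,J,K$ by $\Phi^k$ for $k\ne0$, because their elements are $s^k$ times elements not involving $s$. This proves the claim.

Let $V$ be the image of $X_{17}\cdots X_{67}$, and put $\alpha=x_{14}(e_{q_0})$, $c=x_{47}(1)$ and $t^v=y^v\in T_4$. This is a Hall system with doubling $\Phi$, and $z(v)=x_{17}(e_{q_0}y^v)=x_{17}(e_{q_0}w^v)$.
\end{proof}

\begin{corollary}\label{cor:exist}
There are finitely presented nilpotent-by-abelian groups of derived length at most three containing a tape, and containing a table of type \textup{(P)} for any given $b$. There is a finitely presented nilpotent-by-metabelian group containing a table of type \textup{(Q)}.
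\end{corollary}

\begin{proof}
For a tape, use one state and the rules $(q,2v)=(q,v)$ and $(q,2v+1)=0$.

For a table, regard each coordinate of $\Z^{d+3}$ as a stack of binary digits, with the lowest digit on top. Consider a deterministic machine whose steps push a digit, or pop a digit and branch on it. Its steps are rules with two patterns. Add the rule $(q_{\rm halt},v)=0$. By determinism, two configurations are connected by steps exactly when their runs meet. Hence configurations with halting runs vanish in $M$, and configurations with pairwise disjoint infinite runs are linearly independent.

Use the following machine. It starts in state $q_0$ with an address on the first $d$ stacks and zeros on the others. Two of these other stacks simulate a Turing tape. The machine pops the whole address, computes its name and erases everything else. Its configuration then depends only on the name. It copies the name, in a self-delimiting code, to the last stack, which it never touches again. Then it enumerates $W$, and halts if the name appears.

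Infinite runs belonging to different names cannot meet, because their last stacks eventually differ for ever. So the restriction to $\Z^d$ of the Hall system of Proposition \ref{prop:stack} is a table.
\end{proof}

\section{Restrictions on the possible values}

Let $H$ be amenable and let $\Delta\in M_m(\Z[H])$ be positive, with spectral measure $\nu$ of total mass $m$. The determinant inequality \cite{Sch,ES} says that $\int_{(0,\infty)}\log\lambda\,d\nu(\lambda)\ge0$. It has the following well-known consequence; compare \cite{Gr,LU}.

\begin{lemma}\label{lem:det}
Let $K\ge2$ be an integer with $\|\Delta\|\le K$. For $\varepsilon=2^{-n}$ and $L=K^{1+1/\varepsilon}/\varepsilon$,
\[
0\le\tr_H\bigl((1-\Delta/K)^L\bigr)-\dim_H\ker\Delta\le2m\varepsilon .
\]
\end{lemma}

\begin{proof}
Put $\lambda_0=K^{-1/\varepsilon}$. The determinant inequality gives $\nu((0,\lambda_0])\log(1/\lambda_0)\le m\log K$, so $\nu((0,\lambda_0])\le m\varepsilon$. On $(\lambda_0,K]$ we have $(1-\lambda/K)^L\le e^{-1/\varepsilon}\le\varepsilon$.
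\end{proof}

\begin{lemma}\label{lem:chain}
Let $E$ be free nilpotent of class $c\ge1$ on $\ell$ generators. Let $g_1,\dots,g_k\in E$ have length at most $L$, and assume $g_j\notin\langle g_1,\dots,g_{j-1}\rangle$ for all $j$. Then $k=O(M^2+M\log L)$, where $M=c(\ell+1)^c$.
\end{lemma}

\begin{proof}
The $2^k$ products $g_1^{a_1}\cdots g_k^{a_k}$ with $a_j\in\{0,1\}$ are distinct: if two were equal, the last index $j$ at which they differ would contradict the assumption. They have length at most $\lambda=kL$.

The Magnus map embeds $E$ into the free ring on $\ell$ variables, truncated above degree $c$. There are at most $(\ell+1)^c$ monomials, and an element of length at most $\lambda$ has coefficients of absolute value at most $\lambda^c$. Hence $2^k\le(3kL)^M$, which gives the bound.
\end{proof}

\begin{proposition}\label{prop:upper}
If $G$ is finitely generated, recursively presented and virtually metanilpotent, then $\cC(G)\subset\cP_\kappa$ for some $\kappa$.
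\end{proposition}

\begin{proof}
There is a normal nilpotent subgroup $N$, of class at most $c$ say, such that $Q=G/N$ is virtually nilpotent. Thus $Q$ has solvable word problem and polynomial growth, of degree $\delta$ say. Write a given $x\in\cC(G)$ as $\dim_G\ker\Delta$ with $\Delta\in M_m(\Z[G])$ positive. Let $S$ be a finite symmetric generating set containing the support of $\Delta$, and let $\varepsilon,K,L$ be as in Lemma \ref{lem:det}.

Compute the smallest ball $F\subset Q$, of positive radius, whose outermost sphere $\partial F$ has at most $\varepsilon|F|$ elements. Smaller balls grow by a factor of at least $e^\varepsilon$ at each step. So the radius of $F$ is $O(\varepsilon^{-2})$, and $|F|=O(\varepsilon^{-2\delta})$.

Let $P_F$ be the projection of $\ell^2(G)^m$ onto the coordinates lying over $F$. After choosing coset representatives, $\Delta_F=P_F\Delta P_F$ is a positive matrix of size $m|F|$ over $\Z[N]$, of norm at most $K$. If $p$ is the projection onto $\ker\Delta$, then $\tr_N(P_FpP_F)=|F|x$.

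By positivity $\ker\Delta_F\subset\ker\Delta$, so $\dim_N\ker\Delta_F\le|F|x$. On the other hand, the closure of $P_F(\ker\Delta)$ has $N$-dimension at least $\tr_N(P_FpP_F)$, and $\Delta_F$ maps it into the coordinates over $\partial F$. So $\dim_N\ker\Delta_F\ge|F|x-m|\partial F|$. Lemma \ref{lem:det} for $N$ now gives
\begin{equation}\label{eq:approx}
\Bigl|\,x-\frac1{|F|}\tr_N\bigl((1-\Delta_F/K)^L\bigr)\Bigr|\le3m\varepsilon .
\end{equation}

The entries of $\Delta_F$ involve $\ell\le|S||F|$ explicitly known elements of $N$. Map the free nilpotent group $E$ of class $c$ on $\ell$ generators onto the subgroup they generate, and let $E_0$ be the kernel. It is recursively enumerable, and the trace in \eqref{eq:approx} can be computed from the finite set of elements of $E_0$ of length at most $L$.

Enumerate this finite set, and retain an element only if it is not in the subgroup generated by those retained before. This can be decided, since finitely generated nilpotent groups have solvable membership problem \cite{Ma}. At the start, and after each retained element, print the approximation in \eqref{eq:approx} that would result if $E_0$ were the subgroup generated so far. The last number printed is within $3m\varepsilon$ of $x$.

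We have $\ell=O(\varepsilon^{-2\delta})$ and $\log L=O(1/\varepsilon)$. By Lemma \ref{lem:chain}, the list has length $O(\varepsilon^{-\kappa})$ with $\kappa=4c\delta+1$. Removing the factor $3m$ changes only the implied constant.
\end{proof}

\section{The set of $L^2$-Betti numbers}

\begin{theorem}\label{thm:main}
For a real number $x\ge0$ the following are equivalent.
\begin{enumerate}
\item $x\in\cP$.
\item $x=b_3^{(2)}(\widetilde M)$ for a closed $7$-manifold $M$ whose fundamental group is nilpotent-by-abelian and of derived length at most three.
\item $x$ is an $L^2$-Betti number of the universal covering of a closed manifold with virtually metanilpotent fundamental group.
\item $x$ is an $L^2$-Betti number of a normal covering of a closed manifold whose deck group is recursively presented and virtually metanilpotent.
\end{enumerate}
For each $\kappa$, one fundamental group as in \textup{(2)} serves for all non-negative $x\in\cP_\kappa$. No single virtually metanilpotent fundamental group serves for all non-negative $x\in\cP$.
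\end{theorem}

\begin{proof}
Given $\kappa$, take $G_0$ and $G_1$ from Corollary \ref{cor:exist}, with $b$ as in Proposition \ref{prop:real}. Then $G_0\times G_1^4$ is finitely presented, nilpotent-by-abelian and of derived length at most three, and it gives all non-negative elements of $\cP_\kappa$. Hence (1) implies (2). The implications from (2) to (3) and from (3) to (4) are immediate. Proposition \ref{prop:upper} shows that (4) implies (1). Together with Lemma \ref{lem:classes} it also gives the last assertion.
\end{proof}

\begin{corollary}
The numbers in Theorem \ref{thm:main} form the non-negative part of a real closed field. There is one finitely presented solvable group $G$ of derived length three such that every non-negative weakly computable number is an $L^2$-Betti number of the universal covering of a closed $7$-manifold with fundamental group $G$.
\end{corollary}

The derived length cannot be lowered. Finitely generated metabelian groups have solvable word problem, so by Lemma \ref{lem:det} they give only computable numbers.

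The next result shows that ``virtually metanilpotent'' cannot be replaced by ``solvable'' in Theorem \ref{thm:main}, even with only one more abelian layer.

\begin{theorem}\label{thm:solv}
There is a finitely presented nilpotent-by-metabelian group $G$ such that every non-negative $x\in\cQ$ equals $b_3^{(2)}(\widetilde M)$ for a closed $7$-manifold $M$ with fundamental group $G$. Some of these numbers do not occur for any virtually metanilpotent fundamental group.
\end{theorem}

\begin{proof}
Apply Corollary \ref{cor:exist} and Proposition \ref{prop:real} in case (Q). The second assertion follows from Lemma \ref{lem:classes} and Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
For an arbitrary finitely presented amenable group, one can recompute the trace in Lemma \ref{lem:det} whenever a new relation of length at most $L$ is found. Every $L^2$-Betti number is therefore $\exp\exp(C2^n)$-approximable for some $C$. By the diagonal argument of Lemma \ref{lem:classes}, some numbers computable from the halting problem do not occur. So the bound noted in \cite{Gr} is not attained by amenable groups.

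The exact set for solvable, or amenable, fundamental groups lies between this bound and the non-negative part of $\cQ$. Determining it remains open.
\end{remark}

\end{document}
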